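\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\textit{Step #1.}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

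\title{A sharp Cohn-Vossen inequality in dimension three\\ through a Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a three-dimensional version of the Cohn-Vossen inequality. On a complete non-compact $3$-manifold of non-negative sectional curvature, with principal sectional curvatures $K_1,K_2,K_3$, the scale invariant integral of $\sqrt{K_1K_2K_3}$ is at most $\pi^2$, half the volume of the unit $3$-sphere. No assumption is made on volume growth or on curvature decay. More precisely, we find the best constant for each value of the asymptotic volume ratio, and we show that in positive curvature equality forces the manifold to be a convex hypersurface of $\R^4$. The proof combines a monotonicity formula for the Einstein tensor with the solution of a Darboux-type equation on large convex bodies.
\end{abstract}

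\tableofcontents

\section{Introduction}
This article is about the total curvature of \emph{open} (that is, complete, connected and non-compact) Riemannian manifolds with non-negative sectional curvature. For surfaces, Cohn-Vossen's inequality gives $\int K\le2\pi$. This bound is sharp, is invariant under scaling, and requires nothing about the geometry at infinity. Finding its counterpart in higher dimensions is an old problem (see \cite[Problem 9]{Yau}). If the three properties just listed are to be kept, the simplest form of the problem is the following, where $K_{\min}(x)$ is the least sectional curvature at $x$:
\begin{equation}\tag{CV}\label{eq:CV}
\text{does every open $M^n$ with $\sec\ge0$ satisfy}\quad \int_M K_{\min}^{n/2}\le\tfrac12\Vol(\Sph^n)\,?
\end{equation}
In even dimensions one can try to use the Chern--Gauss--Bonnet integrand. In odd dimensions there is no such integrand.

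We answer \eqref{eq:CV} for $n=3$, in a stronger form. Let $K_1,K_2,K_3$ be the principal sectional curvatures of an open $3$-manifold $M$ with $\sec\ge0$, and write its asymptotic volume ratio as $\cos^2\alpha$, with $\alpha\in[0,\pi/2]$. We obtain two results.
\begin{enumerate}
\item An inequality, which is sharp for each $\alpha$:
\begin{equation}\label{eq:intro}
\int_M\sqrt{K_1K_2K_3}\ \le\ 2\pi(\alpha-\sin\alpha\cos\alpha)\ \le\ \pi^2 .
\end{equation}
\item A rigidity statement: if $\sec>0$ and the first inequality is an equality, then $M$ is isometric to a convex hypersurface of $\R^4$.
\end{enumerate}
The earlier work can be arranged as follows.
\begin{itemize}
\item $n=2$: the inequality was proved by Cohn-Vossen in 1935 \cite{CV}.
\item $n=4$: in 1974--75, Poor \cite{Poor} and Walter \cite{Walter} bounded the Chern--Gauss--Bonnet integral by the Euler characteristic. In this dimension the integrand controls $K_{\min}^2$ pointwise.
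\item Any $n$, first power of the curvature: Petrunin \cite{Pet} proved that $\int_{B_r}\Sc\le C(n)r^{n-2}$ when $\sec\ge0$. Sharp asymptotic constants in low dimensions were found in 2026 by Xu \cite{Xu}; for $n=3$ see also Hu \cite{Hu}, Chan, Lee and Li \cite{CLL}, and the earlier paper of Munteanu and Wang \cite{MW}. Under $\Ric\ge0$ alone, Yau's conjectured bound fails for $n=3$, as shown by Hao and Zhu \cite{HZ}. For $n\ge3$ these estimates concern an integral that grows with $r$.
\item Any $n$, critical scaling: in 2020 Li and Naber \cite{LN} bounded, in terms of $n$ and $\varepsilon$, the number of disjoint balls that are $\varepsilon$-far from splitting off a line. This limits the number of places where curvature concentrates, but it does not bound a curvature integral.
\item $n=3$: the functional in \eqref{eq:intro} is the \emph{volume of the Einstein tensor}. In 2004 Chow and Hamilton \cite{CH} showed that it is monotone under the cross curvature flow on closed manifolds of negative curvature.
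\end{itemize}
To our knowledge no universal bound for $\int K_{\min}^{3/2}$, sharp or not, was available in dimension three, and we do not know of \eqref{eq:intro} having been conjectured in print. We do not treat closed manifolds or dimensions $n\ge5$.

\subsection{Notation and conventions}
All manifolds are smooth and three-dimensional. Symmetric $2$-tensors are identified with endomorphisms, and $\ip{A}{B}=\tr(AB)$. The curvature tensor is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. On an open manifold we fix a point $o$, and write $r=d(o,\cdot)$ and $B_\rho=B_\rho(o)$.

\begin{definition}[Einstein tensor and total curvature]
We set $T=\frac12\Sc\,g-\Ric$. For a unit vector $e$, the number $T(e,e)$ is the sectional curvature of the plane $e^\perp$. The eigenvalues of $T$ are the \textbf{principal sectional curvatures} $K_1,K_2,K_3$. When $\sec\ge0$ we put
\[
z=\sqrt{\det T}=\sqrt{K_1K_2K_3},\qquad Z(\Omega)=\int_\Omega z .
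\]
\end{definition}

\begin{definition}[Asymptotic volume ratio]
For an open manifold with $\sec\ge0$,
\[
v(M)=\lim_{\rho\to\infty}\frac{\Vol(B_\rho)}{\frac43\pi\rho^3}\in[0,1].
\]
\end{definition}

Our constants are expressed through the non-increasing function
\begin{equation}\label{eq:phi}
\varphi(x)=\sup_{0\le\theta<\pi/2}\,(\theta-x\tan\theta),\qquad x\in[0,1].
\end{equation}
One computes $\varphi(\cos^2\alpha)=\alpha-\sin\alpha\cos\alpha$. Thus $2\pi\varphi(\cos^2\alpha)$ is the volume of a ball of radius $\alpha$ in $\Sph^3$, and $2\pi\varphi(0)=\pi^2$.

\subsection{The tools: an overview}
\paragraph{The model case.} Let $M$ be a convex graph in $\R^4$, with height function $u$ and second fundamental form $S$. The Gauss equation reads $T=\cof S$. Hence $z=\det S$, and $Z(M)$ is the volume of the Gauss image, which lies in a hemisphere. Moreover $S=\nabla^2u/\sqrt{1-|\nabla u|^2}$. A general metric has no such embedding, but we can keep one scalar equation out of this picture.

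\paragraph{Darboux equation.} Given a convex function $u$ with $|\nabla u|<1$, we \emph{define} $S$ by the last formula, and we ask that $\det S=z$. This is a three-dimensional form of Darboux's classical equation for the height function of a surface. In Section~\ref{sec:darboux} we show that it can be solved on any convex body, however large the right hand side is.

\paragraph{Monotonicity formula.} The tensor $T$ is non-negative and divergence free. Pairing such a tensor with the Hessian of a solution of a Monge--Amp\`ere equation is the idea behind Serre's compensated integrability \cite{Serre}. On manifolds, arguments of this kind usually lose a power of $v(M)$, as in Brendle's Sobolev inequality \cite{Brendle}. We avoid this loss by showing that $\ip TS-\det S$ is an exact divergence, whose flux is controlled by the Gauss--Bonnet theorem on the boundary. The identity belongs to the same family as Chern's transgression formula \cite{Chern} and Reilly's identities for Newton tensors \cite{Reilly}. We prove it directly in Section~\ref{sec:mono}.

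\section{Preliminaries}
With respect to any local orientation, the curvature tensor of a $3$-manifold and the contracted Bianchi identity take the form
\begin{equation}\label{eq:curv}
R(X,Y)W=W\times T(X\times Y),\qquad \Div T=0 .
\end{equation}
The cofactor of a symmetric endomorphism $A$ is characterized by $(\cof A)(X\times Y)=AX\times AY$. It satisfies $(\cof A)A=(\det A)I$. If $T\ge0$ and $S>0$, the arithmetic-geometric mean inequality for the eigenvalues of $S^{1/2}TS^{1/2}$ gives
\begin{equation}\label{eq:amgm}
\ip TS\ge3\,z^{2/3}(\det S)^{1/3}.
\end{equation}

\begin{definition}[Convex bodies]
A \textbf{convex body} is a compact connected domain $\Omega$ with smooth boundary in a Riemannian $3$-manifold, which carries a function $\beta\in C^\infty(\Omega)$ with $\nabla^2\beta>0$ on $\Omega$ and $\beta=0$ on $\partial\Omega$. We denote by $\nu$ the outer unit normal, by $\II=\nabla\nu$ the second fundamental form, by $G=\det\II$ the Gauss--Kronecker curvature, and by $K_\partial$ the intrinsic curvature of $\partial\Omega$.
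\end{definition}

A function $\beta$ as above has no interior maximum, so $\partial_\nu\beta\ge0$. On $T\partial\Omega$ we have $\nabla^2\beta=(\partial_\nu\beta)\II$, hence $\partial_\nu\beta>0$ and $\II>0$. All critical points of $\beta$ are non-degenerate minima, so by Morse theory $\Omega$ is diffeomorphic to a ball. The Gauss equation and the Gauss--Bonnet theorem then give
\begin{equation}\label{eq:GB}
K_\partial=T(\nu,\nu)+G,\qquad\int_{\partial\Omega}K_\partial=4\pi .
\end{equation}
In particular $0<G\le K_\partial$ when $\sec\ge0$.

Besides standard comparison geometry, we use the following four results.

\begin{theorem}[Guan \cite{Guan}]\label{thm:guan}
Let $\Omega$ be a compact smooth domain in a Riemannian manifold, and let $F$ be a smooth positive function on its tangent bundle. Suppose that some $\underline u\in C^\infty(\Omega)$ satisfies $\nabla^2\underline u>0$ and $\det\nabla^2\underline u\ge F(x,\nabla\underline u)$ on $\Omega$, and $\underline u=0$ on $\partial\Omega$. Then there is $u\in C^\infty(\Omega)$ with $\nabla^2u>0$ and $\det\nabla^2u=F(x,\nabla u)$ on $\Omega$, and $u=0$ on $\partial\Omega$.
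\end{theorem}

For an open manifold, let $b(x)=\sup_\gamma\lim_{t\to\infty}\bigl(t-d(x,\gamma(t))\bigr)$ be the Busemann function, the supremum being taken over all rays $\gamma$ from $o$.

\begin{theorem}[Greene--Wu \cite{GW}; see also \cite{CW}]\label{thm:GW}
If $M$ is open and $\sec>0$, then $e^b$ is strictly convex, and there is $\beta\in C^\infty(M)$ with $\nabla^2\beta>0$ and $|\beta-e^b|\le1$.
\end{theorem}

\begin{theorem}[Cabezas-Rivas--Wilking \cite{CW}]\label{thm:CW}
If $(M^3,g)$ is open and $\sec\ge0$, there is a smooth Ricci flow $g_t$, $t\in[0,t_0]$, of complete metrics with $\sec\ge0$ and $g_0=g$.
\end{theorem}

\begin{theorem}[Petrunin \cite{Pet}]\label{thm:pet}
There is a constant $C_{\mathrm P}$ such that $\int_{B_\rho}\Sc\le C_{\mathrm P}\,\rho$ for every ball in a complete $3$-manifold with $\sec\ge0$.
\end{theorem}

The last two theorems serve only to pass from $\sec>0$ to $\sec\ge0$.

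\subsection{The results: precise statements}
\begin{theorem}[Open manifolds]\label{thm:main}
Let $M$ be an open $3$-manifold with $\sec\ge0$. Then
\begin{equation}\label{eq:main}
Z(M)\le2\pi\,\varphi(v(M))\le\pi^2 .
\end{equation}
For each $v\in[0,1]$ the first inequality is attained by a manifold with $v(M)=v$. If it is attained and $\sec>0$, then $M$ is isometric to the boundary of a convex set in $\R^4$.
\end{theorem}

There is also a version for compact domains, in which the bound depends only on the geometry of the boundary.

\begin{theorem}[Convex bodies]\label{thm:body}
Let $\Omega$ be a convex body with $\sec\ge0$. Then
\[
Z(\Omega)\le\frac12\int_{\partial\Omega}K_\partial\,\varphi\Bigl(\frac{G}{K_\partial}\Bigr)\le\pi^2 .
\]
\end{theorem}

The first inequality is an equality for balls of radius less than $\pi/2$ in $\Sph^3$. Since $z\ge K_{\min}^{3/2}$, Theorem~\ref{thm:main} answers \eqref{eq:CV} and gives a compactness criterion of Bonnet--Myers type.

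\begin{corollary}[Least sectional curvature]
Every open $3$-manifold with $\sec\ge0$ satisfies $\int_MK_{\min}^{3/2}\le\pi^2$. In particular, a complete connected $3$-manifold with $\sec\ge0$ is compact if $K_{\min}\ge1$ on a set of volume greater than $\pi^2$.
\end{corollary}

The constant is optimal here too. To see this, take $dt^2+f(t)^2g_{\Sph^2}$ with $f$ smooth, concave, non-decreasing and equal to $\sin t$ on $[0,\pi/2-\varepsilon]$.

\section{A monotonicity formula}\label{sec:mono}
\begin{definition}[Admissible functions]
A function $u\in C^\infty(\Omega)$ on a convex body is \textbf{admissible} if $\nabla^2u>0$ and $|\nabla u|<1$ on $\Omega$, and $u=0$ on $\partial\Omega$. Its \textbf{angle} $\theta\in[0,\pi/2)$ and its \textbf{shape tensor} $S$ are defined by
\[
|\nabla u|=\sin\theta,\qquad S=\frac{\nabla^2u}{\cos\theta}.
\]
\end{definition}

We first compute the divergence of the cofactor of a Hessian.

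\begin{lemma}\label{lem:cof}
Let $u$ be smooth, and set $p=\nabla u$, $A=\nabla^2u$, $N=\cof A$. Then
\[
\Div N=TAp-\ip TA\,p .
\]
\end{lemma}

\begin{proof}
Fix a point and an oriented orthonormal frame that is parallel at that point. For cyclic triples $(i,j,k)$ we have $Ne_i=Ae_j\times Ae_k$. Differentiating and relabelling,
\[
\Div N=\sum_{\mathrm{cyc}}\bigl((\nabla_iA)e_j-(\nabla_jA)e_i\bigr)\times Ae_k .
\]
The expression in parentheses is $R(e_i,e_j)p$, which equals $p\times Te_k$ by \eqref{eq:curv}. Therefore
\[
\Div N=\sum_k(p\times Te_k)\times Ae_k=\sum_k\bigl(\ip p{Ae_k}Te_k-\ip{Te_k}{Ae_k}p\bigr).\qedhere
\]
\end{proof}

\begin{theorem}[Monotonicity formula]\label{thm:mono}
If $u$ is admissible on a convex body $\Omega$, then
\begin{equation}\tag{MF}\label{eq:MF}
\int_\Omega\bigl(\ip TS-\det S\bigr)=\int_{\partial\Omega}\bigl(\theta\,K_\partial-G\tan\theta\bigr).
\end{equation}
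\end{theorem}

\begin{proof}
Keep the notation of Lemma~\ref{lem:cof}, and let $s=|p|^2$, so that $\nabla s=2Ap$.

\step1 By \eqref{eq:curv} and Lemma~\ref{lem:cof},
\[
\Div(Tp)=\ip TA,\qquad\Div(Np)=3\det A+\ip{Tp}{Ap}-s\ip TA .
\]
Also $\ip{Np}{Ap}=s\det A$. Hence, for smooth functions $a_1,a_2$, the field $V=a_1(s)Tp+a_2(s)Np$ satisfies
\[
\Div V=(a_1-sa_2)\ip TA+(2a_1'+a_2)\ip{Tp}{Ap}+(3a_2+2sa_2')\det A .
\]

\step2 The middle term has no sign, so we remove it. Choose
\[
a_1(s)=\frac{\arcsin\sqrt s}{\sqrt s},\qquad a_2=-2a_1' .
\]
Both functions are smooth on $[0,1)$. We have $a_1-sa_2=a_1+2sa_1'=(1-s)^{-1/2}$. Differentiating this identity gives $3a_2+2sa_2'=-(1-s)^{-3/2}$. Thus
\[
\Div V=\frac{\ip TA}{\cos\theta}-\frac{\det A}{\cos^3\theta}=\ip TS-\det S .
\]

\step3 On $\partial\Omega$ we have $p=\nu\sin\theta$ with $\theta>0$, and the restriction of $A$ to $T\partial\Omega$ is $\II\sin\theta$. So $N(\nu,\nu)=G\sin^2\theta$. Moreover
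\[
a_1=\frac{\theta}{\sin\theta},\qquad a_2=\frac{a_1-(1-s)^{-1/2}}{s}=\frac{\theta-\tan\theta}{\sin^3\theta}.
\]
It follows that $\ip V\nu=\theta\,T(\nu,\nu)+(\theta-\tan\theta)G$. By \eqref{eq:GB} this is $\theta K_\partial-G\tan\theta$, and the divergence theorem concludes the proof.
\end{proof}

\begin{remark}
If $\sec\ge0$ and $\det S\le z$, then \eqref{eq:amgm} gives
\begin{equation}\label{eq:sign}
\ip TS-\det S\ge2\det S>0 .
\end{equation}
Applied to the sublevel sets of $u$, the formula then says that the flux $\int_{\{u=t\}}(\theta K_\partial-G\tan\theta)$ increases with $t$. By \eqref{eq:GB}, it never exceeds $2\pi^2$.
\end{remark}

\section{The Darboux equation}\label{sec:darboux}
In this section $\Omega$ is a convex body with $\sec\ge0$. We write $d$ for the distance from $\partial\Omega$ and $D=\max_\Omega d$, and we fix $c>0$ with $\II\ge c$. For $0<\eta\le\frac12$ let
\[
\chi_\eta(t)=t-\frac{\eta t^2}{2D}.
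\]
On $[0,D]$ we have $1-\eta\le\chi_\eta'\le1$, and hence $(1-\eta)t\le\chi_\eta(t)\le t$.

Multiples of $-\chi_\eta(d)$ will be our lower barriers. They are not smooth, but we only need to know what happens when they touch a smooth function from below.

\begin{lemma}[Barriers]\label{lem:touch}
Let $\kappa>0$ and $u\in C^2(\Omega)$. If $u+\kappa\chi_\eta(d)$ has a local minimum at an interior point $x$, then
\[
|\nabla u(x)|\ge(1-\eta)\kappa,\qquad\det\nabla^2u(x)\ge\frac{\kappa^3c^2\eta}{4D}.
\]
\end{lemma}

\begin{proof}
Let $\gamma\colon[0,\ell]\to\Omega$ be a unit speed shortest geodesic from $x$ to $\partial\Omega$, so that $\gamma'(\ell)=\nu$. Put $e=\gamma'(0)$, and write a given tangent vector at $x$ as $w=ae+w^\perp$ with $w^\perp\perp e$. Extend $w^\perp$ by parallel transport along $\gamma$.

Consider a variation of $\gamma$ with variation field $a(1-t/\ell)\gamma'+w^\perp$, whose initial points are $\exp_x(sw)$ and whose final points lie on $\partial\Omega$. Its length $L(s)$ satisfies $L(0)=\ell$, $L'(0)=-a$ and
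\[
L''(0)=-\int_0^\ell\ip{R(w^\perp,\gamma')\gamma'}{w^\perp}\,dt-\II(w^\perp,w^\perp)\le-c|w^\perp|^2 .
\]
We have $d(\exp_x(sw))\le L(s)$, and $\chi_\eta$ is increasing on a neighborhood of $[0,D]$. Therefore
\[
s\longmapsto u(\exp_x(sw))+\kappa\chi_\eta(L(s))
\]
has a local minimum at $s=0$. Its first derivative gives $\nabla u(x)=\kappa\chi_\eta'(\ell)e$. Its second derivative gives
\[
\nabla^2u(w,w)\ge\kappa\Bigl(\frac\eta D\,a^2+(1-\eta)c\,|w^\perp|^2\Bigr).
\]
Since $1-\eta\ge\frac12$, both assertions follow.
\end{proof}

\begin{theorem}[Solvability]\label{thm:solve}
For every smooth $h>0$ on $\Omega$ there is an admissible function with $\det S=h$, that is,
\begin{equation}\tag{DE}\label{eq:DE}
\det\nabla^2u=h\,\bigl(1-|\nabla u|^2\bigr)^{3/2}.
\end{equation}
\end{theorem}

\paragraph{Summary of the proof.} We truncate the right hand side, so that Theorem~\ref{thm:guan} applies. We then compare the solution with a barrier of slope close to $1-\eta$. The Hessian determinant of the barrier is at least of order $\eta$, while at that slope the right hand side is of order $\eta^{3/2}$. For small $\eta$, this keeps the gradient out of the truncated range.

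\begin{proof}
Let $H=\max h$, and fix $\eta\in(0,\frac12]$ so small that
\begin{equation}\label{eq:eta}
8H\eta^{3/2}<\frac{c^2\eta}{32D}.
\end{equation}

\step1 Choose a smooth non-increasing function $f\colon[0,\infty)\to(0,1]$ with $f(s)=(1-s)^{3/2}$ for $s\le(1-\eta)^2$. Set $F(x,p)=h(x)f(|p|^2)$. Since $F\le H$, a large multiple of the function $\beta$ in the definition of a convex body is a subsolution. Theorem~\ref{thm:guan} gives $u\in C^\infty(\Omega)$ with $\nabla^2u>0$ and $\det\nabla^2u=F(x,\nabla u)$, vanishing on $\partial\Omega$.

\step2 We claim that $u+(1-\eta)\chi_\eta(d)\ge0$. Otherwise this function has a negative minimum at an interior point $x$. Lemma~\ref{lem:touch}, with $\kappa=1-\eta\ge\frac12$, gives $|\nabla u(x)|\ge(1-\eta)^2$ and
\[
\frac{c^2\eta}{32D}\le\det\nabla^2u(x)\le Hf\bigl((1-\eta)^4\bigr)\le H(4\eta)^{3/2}.
\]
This contradicts \eqref{eq:eta}.

\step3 We now know that $-(1-\eta)d\le u\le0$, so $|\nabla u|\le1-\eta$ on $\partial\Omega$. The gradient of $|\nabla u|^2$ is $2\nabla^2u(\nabla u)$, which vanishes only where $\nabla u=0$. Hence $|\nabla u|$ attains its maximum on the boundary. So $|\nabla u|\le1-\eta$ on $\Omega$, and $u$ solves \eqref{eq:DE}.
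\end{proof}

\section{Large convex bodies}
To bring $v(M)$ into the estimate, we need a lower bound for $\int G$, and we need solutions whose angle is almost constant along the boundary. Throughout this section $M$ is open and $\sec>0$. In particular $z$ is smooth and positive.

\begin{lemma}[Almost round bodies]\label{lem:round}
Let $\beta$ be as in Theorem~\ref{thm:GW}, and let $\eta\in(0,1)$. For all large $R$, the set $\Omega_R=\{\beta\le e^R\}$ is a convex body which contains every geodesic segment with endpoints in it, and
\[
B_{(1-\eta)R}\subset\Omega_R\subset B_{(1+\eta)R}.
\]
\end{lemma}

\begin{proof}
We first recall why $b/r\to1$ at infinity. Clearly $b\le r$. If $x_j\to\infty$, then, along a subsequence, minimal segments from $o$ to $x_j$ converge to a ray $\gamma$. They meet $\gamma$ at $o$ at angles $\delta_j\to0$. By Toponogov's theorem,
\[
d(x_j,\gamma(t))^2\le r(x_j)^2+t^2-2t\,r(x_j)\cos\delta_j .
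\]
Letting $t\to\infty$ gives $b(x_j)\ge r(x_j)\cos\delta_j$.

The two inclusions now follow from $|\beta-e^b|\le1$. The other assertions hold because $\beta$ is proper and $\nabla^2\beta>0$.
\end{proof}

\begin{lemma}[Total curvature of the boundary]\label{lem:HK}
Every convex body $\Omega\subset M$ satisfies $\int_{\partial\Omega}G\ge4\pi v(M)$.
\end{lemma}

\begin{proof}
Let $\kappa_1,\kappa_2>0$ be the principal curvatures of $\partial\Omega$. By the Heintze--Karcher comparison theorem \cite{HK}, the Jacobian of $(y,t)\mapsto\exp_y(t\nu)$ is at most $(1+t\kappa_1)(1+t\kappa_2)$ up to the first focal point. Thus
\[
\Vol\{x:0<d(x,\Omega)\le\rho\}\le\int_{\partial\Omega}\int_0^\rho(1+t\kappa_1)(1+t\kappa_2)\,dt .
\]
Divide by $\frac43\pi\rho^3$ and let $\rho\to\infty$.
\end{proof}

\begin{proposition}[Almost constant angle]\label{prop:angle}
Let $\rho>0$ and $0<\eta\le\frac1{10}$. There are a convex body $\Omega\supset B_\rho$ and an admissible function $u$ on it such that:
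\begin{enumerate}
\item[(i)] $\det S\le z$ on $\Omega$, and $\det S=z$ on $B_\rho$;
\item[(ii)] the oscillation of $\theta$ on $\partial\Omega$ is at most $\omega(\eta):=\arccos(1-8\eta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step1 Take $\Omega=\Omega_R$ as in Lemma~\ref{lem:round}, with $\eta R\ge\rho+1$. Let $c,D,d,\chi_\eta$ be as in Section~\ref{sec:darboux}, and put $Q=\overline{B}_{\rho+1}$. Using a cut-off function, choose a smooth $h$ on $\Omega$ with
\[
0<h\le z,\qquad h=z\ \text{ on }B_\rho,\qquad h<\frac{c^2\eta^4}{4D}\ \text{ on }\Omega\setminus Q .
\]
Let $u$ be given by Theorem~\ref{thm:solve}. Then (i) holds. Set $m=-\min_Qu>0$.

\step2 We bound the slope on the boundary from below. Let $y\in\partial\Omega$, and let $x\in Q$ satisfy $u(x)=-m$. A minimal segment from $x$ to $y$ lies in $\Omega$ and has length at most $(1+2\eta)R$. Since $u$ is convex along it,
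\[
|\nabla u(y)|\ge\sigma:=\frac m{(1+2\eta)R}.
\]
In particular $\sigma<1$.

\step3 We bound the slope from above. Let
\[
\kappa=\eta+\frac m{(1-\eta)(1-2\eta)R}.
\]
On $Q$ we have $d\ge(1-2\eta)R$, so $u+\kappa\chi_\eta(d)>0$ there. This function vanishes on $\partial\Omega$. If it had a negative minimum, the minimum would be attained at an interior point outside $Q$. At that point Lemma~\ref{lem:touch} and \eqref{eq:DE} would give
\[
\frac{c^2\eta^4}{4D}\le\frac{\kappa^3c^2\eta}{4D}\le\det\nabla^2u\le h,
\]
against the choice of $h$. Hence $-\kappa d\le u\le0$, and $|\nabla u|\le\kappa$ on $\partial\Omega$.

\step4 Since $\sigma<1$ and $\eta\le\frac1{10}$,
\[
\kappa-\sigma=\eta+\sigma\,\frac{5\eta-2\eta^2}{(1-\eta)(1-2\eta)}\le8\eta .
\]
So the oscillation of $\sin\theta$ on $\partial\Omega$ is at most $8\eta$. As $\arcsin$ is increasing and convex on $[0,1]$, this implies (ii).
\end{proof}

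\section{Proof of the main theorems}
We begin with Theorem~\ref{thm:body}. We then prove the inequality of Theorem~\ref{thm:main}, first for $\sec>0$ and then for $\sec\ge0$, and finally we discuss equality.

\subsection{Convex bodies}
\begin{proof}[Proof of Theorem~\ref{thm:body}]
Given $\varepsilon>0$, choose a smooth $h$ with $z<h<z+\varepsilon$, and let $u$ be given by Theorem~\ref{thm:solve}. By \eqref{eq:amgm},
\[
\ip TS-\det S\ge3z-h\ge2z-\varepsilon .
\]
By \eqref{eq:phi}, $\theta K_\partial-G\tan\theta\le K_\partial\,\varphi(G/K_\partial)$. Insert both inequalities in \eqref{eq:MF} and let $\varepsilon\to0$. The bound by $\pi^2$ follows from $\varphi\le\pi/2$ and \eqref{eq:GB}.
\end{proof}

\subsection{Positive curvature}
Assume $\sec>0$, and write $v=v(M)$. Let $\Omega$ and $u$ be given by Proposition~\ref{prop:angle}, and let $\theta_0=\min_{\partial\Omega}\theta$. By \eqref{eq:GB} and Lemma~\ref{lem:HK}, the right hand side of \eqref{eq:MF} is at most
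\[
4\pi\bigl(\theta_0+\omega(\eta)\bigr)-4\pi v\tan\theta_0\le4\pi\varphi(v)+4\pi\omega(\eta).
\]
By \eqref{eq:sign} the integrand on the left hand side is positive, and on $B_\rho$ it equals $\ip TS-z$. Therefore
\begin{equation}\label{eq:deficit}
2Z(B_\rho)+\int_{B_\rho}\bigl(\ip TS-3z\bigr)\le4\pi\varphi(v)+4\pi\omega(\eta).
\end{equation}
The integral on the left is non-negative by \eqref{eq:amgm}. Letting $\eta\to0$ and $\rho\to\infty$ proves \eqref{eq:main} in this case.

\subsection{Non-negative curvature}
Assume now $\sec\ge0$. If $z\equiv0$ there is nothing to prove, so suppose that $T>0$ at some point. Let $g_t$ be the Ricci flow of Theorem~\ref{thm:CW}. For small $t>0$ the curvature operator is still positive at that point. Hamilton's strong maximum principle \cite{Ham}, which is a local statement, then shows that it is positive everywhere. Hence
\begin{equation}\label{eq:flow}
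Z(M,g_t)\le2\pi\varphi\bigl(v(M,g_t)\bigr)\qquad\text{for small }t>0 .
\end{equation}

We check that $v(M,g_t)\ge v(M,g)$, using a volume estimate from \cite{CW}. Let $B^t_\rho$ denote the ball about $o$ for $g_t$. Distances do not increase along the flow, so $B^0_\rho\subset B^t_\rho$. By Theorem~\ref{thm:pet},
\[
\frac d{dt}\Vol_{g_t}(B^0_\rho)=-\int_{B^0_\rho}\Sc_{g_t}\,d\mathrm{Vol}_{g_t}\ge-C_{\mathrm P}\,\rho .
\]
Thus $\Vol_{g_t}(B^t_\rho)\ge\Vol_g(B^0_\rho)-C_{\mathrm P}\,t\rho$. Dividing by $\rho^3$ and letting $\rho\to\infty$ gives the claim.

Since $\varphi$ is non-increasing, \eqref{eq:flow} yields $Z(M,g_t)\le2\pi\varphi(v(M,g))$. As $t\to0$ the metrics converge to $g$ smoothly on compact sets, so Fatou's lemma gives \eqref{eq:main}.

\subsection{Sharpness and rigidity}
\begin{example}
For $v=1$, equality holds on $\R^3$. For $0<\alpha\le\pi/2$, let $f$ be a smooth even function with $f''>0$ and $f'(t)\to\tan\alpha\in(0,\infty]$ as $t\to\infty$. Let $M\subset\R^4$ be the graph of $x\mapsto f(|x|)$. Its metric has the form $dt^2+y(t)^2g_{\Sph^2}$ with $y'\to\cos\alpha$, so $v(M)=\cos^2\alpha$. The function $z$ is the Jacobian of the Gauss map, which is a diffeomorphism onto a ball of radius $\alpha$ in $\Sph^3$. Hence $Z(M)=2\pi\varphi(\cos^2\alpha)$.
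\end{example}

It remains to prove the last assertion of Theorem~\ref{thm:main}. Suppose that $\sec>0$ and $Z(M)=2\pi\varphi(v(M))$. The tensor
\[
S_0=z\,T^{-1}
\]
is positive and satisfies the Gauss equation $\cof S_0=T$. We show that it also satisfies the Codazzi equation.

\step1 Apply Proposition~\ref{prop:angle} with $\rho_j\to\infty$ and $\eta_j\to0$. This gives functions $u_j$, with angles $\theta_j$ and shape tensors $S_j$. By \eqref{eq:deficit},
\[
0\le\int_{B_{\rho_j}}\bigl(\ip T{S_j}-3z\bigr)\le2Z(M\setminus B_{\rho_j})+4\pi\omega(\eta_j)\longrightarrow0 .
\]
On $B_{\rho_j}$ the positive tensor $P_j=z^{-1}T^{1/2}S_jT^{1/2}$ has determinant one. If $\lambda_1,\lambda_2,\lambda_3$ are its eigenvalues, then
\[
\ip T{S_j}-3z=z\sum_{i=1}^3(\lambda_i-1-\log\lambda_i).
\]
For each $\varepsilon>0$ there is $C_\varepsilon$ such that $|\lambda-1|\le\varepsilon+C_\varepsilon(\lambda-1-\log\lambda)$ for all $\lambda>0$. Hence $P_j\to I$, and so $S_j\to S_0$, in $L^1_{\mathrm{loc}}(M)$.

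\step2 Put $p_j=\nabla u_j$ and $\psi_j=\cos\theta_j$. Then
\[
|p_j|^2+\psi_j^2=1,\qquad\nabla p_j=\psi_jS_j,\qquad\nabla\psi_j=-S_jp_j .
\]
So $(p_j,\psi_j)$ is bounded in $L^\infty_{\mathrm{loc}}$ and in $W^{1,1}_{\mathrm{loc}}$. A subsequence converges almost everywhere to a pair $(p,\psi)$ with $\psi\ge0$ and
\begin{equation}\label{eq:parallel}
|p|^2+\psi^2=1,\qquad\nabla p=\psi S_0,\qquad\nabla\psi=-S_0p
\end{equation}
in the weak sense. Since $S_0$ is smooth, these equations show inductively that $p$ and $\psi$ are smooth.

In fact $\psi>0$ everywhere. A zero of $\psi$ would be a minimum, so there we would have $S_0p=0$ and $|p|=1$. This is impossible because $S_0>0$.

\step3 Let $C(X,Y)=(\nabla_XS_0)Y-(\nabla_YS_0)X$. Differentiating \eqref{eq:parallel},
\begin{align*}
R(X,Y)p&=\psi\,C(X,Y)+\ip p{S_0Y}S_0X-\ip p{S_0X}S_0Y\\
&=\psi\,C(X,Y)+p\times(S_0X\times S_0Y).
\end{align*}
By the Gauss equation and \eqref{eq:curv}, the last term equals $p\times T(X\times Y)=R(X,Y)p$. Hence $\psi C=0$, and so $C=0$.

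By Lemma~\ref{lem:round}, $M$ is an increasing union of balls, so it is simply connected. The fundamental theorem of hypersurfaces gives an isometric immersion $M\to\R^4$ with second fundamental form $S_0>0$. Since $M$ is complete, Sacksteder's theorem \cite{Sack} shows that the immersion is an embedding onto the boundary of a convex set. This completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
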